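# Invariant subbundles of arbitrary local systems over affine invariant manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avila, Eskin and Möller proved that the isometric subbundle of the Hodge bundle over an affine invariant manifold is flat. Filip and Eskin–Filip–Wright later described all $SL(2,\mathbb R)$-invariant subbundles of the Hodge bundle and its tensor constructions. We prove this rigidity for every finite-dimensional local system over every local field, assuming no Hodge structure, semisimplicity or integrability. We also show that invariance under a Zariski dense subgroup of $SL(2,\mathbb R)$ suffices.

## 1. Introduction

### Setting

Let $\mathcal N$ be an affine invariant submanifold of a stratum of Abelian differentials, regarded as a connected orbifold immersed in the stratum [EMM, SY]. Let $\mathcal N_1$ be its area-one locus and $\nu$ the affine probability measure. By [EM], every ergodic $SL(2,\mathbb R)$-invariant probability measure arises this way.

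Let $\widetilde{\mathcal N}\supset\widetilde{\mathcal N}_1$ be the universal covers and $\Gamma$ the orbifold fundamental group. Let $T\subset H^1(M,\Sigma;\mathbb R)$ be the real tangent space. Write $p$ for the projection to absolute cohomology and $\langle\,,\rangle$ for the intersection form pulled back to $T$. The real and imaginary parts of the periods give a local diffeomorphism
$$(a,b):\widetilde{\mathcal N}\to T\times T,$$
equivariant for a representation $h:\Gamma\to GL(T)$. The area is $\langle a,b\rangle$. The *tautological plane* $\Pi(x)=\operatorname{span}(a(x),b(x))$ belongs to the variety $X$ of 2-planes in $T$ on which $\langle\,,\rangle$ is nonzero.

Let $k$ be a local field and let $\rho:\Gamma\to GL(V)$ be **any** finite-dimensional representation over $k$. A *subbundle* is a $\Gamma$-equivariant measurable map $E:\widetilde{\mathcal N}_1\to \operatorname{Gr}(V)$, taken modulo null sets. One-parameter subgroups of $SL(2,\mathbb R)$ lift to flows on $\widetilde{\mathcal N}$ that commute with $\Gamma$. We call $E$ *invariant* if it is invariant under all these flows, and *flat* if it is almost everywhere constant. The same words apply to sections. We write $g_t=\operatorname{diag}(e^t,e^{-t})$.

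### Previous results

Avila, Eskin and Möller [AEM, Theorems 1.3–1.5] proved that the Forni subspace, the maximal isometric invariant subbundle of $H^1$, is flat and orthogonal to $p(T)$. They deduced that $p(T)$ is symplectic and that $H^1$ is semisimple.

Filip [Fi] proved that every invariant subbundle of a tensor construction on $H^1$ is polynomial in period coordinates. Eskin, Filip and Wright [EFW] extended polynomiality to relative cohomology. They proved that the algebraic hull of the Kontsevich–Zorich cocycle is the stabilizer of the tautological plane in the Zariski closure of monodromy. Baron [Ba] recently extended Filip's results to the Hodge bundle over products of strata, a direction we do not pursue.

To my knowledge these are the strongest results available. All of them concern bundles built from the cohomology of the surface, and their proofs use the Hodge metric and the Lyapunov exponents of the bundle.

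### New results

Let $G$ be the Zariski closure of $\rho(\Gamma)$. For $k=\mathbb R$ or $\mathbb C$, let $\widehat G\subset GL(V)\times GL(T\otimes k)$ be the Zariski closure of $(\rho,h)(\Gamma)$.

**Theorem 1.** *Let $E$ be an invariant subbundle of an arbitrary local system $V$ over $\mathcal N$.*

1. *If $k=\mathbb R$ or $\mathbb C$, then $E=\Phi\circ\Pi$ almost everywhere, where $\Phi:X\to\operatorname{Gr}(V)$ is a $\widehat G$-equivariant morphism of $k$-varieties. Every invariant section of $V$ is a polynomial in $a\wedge b/\langle a,b\rangle$.*
2. *If $k$ is non-archimedean, then $E$ is flat.*

The *algebraic hull* of $V$ is the smallest Zariski closed subgroup $H\subset GL(V)$, up to conjugacy, that admits an invariant $\Gamma$-equivariant measurable map $\widetilde{\mathcal N}_1\to GL(V)/H$ [Zi, §9.2].

**Theorem 2.** *If $k=\mathbb R$ or $\mathbb C$, the algebraic hull of $V$ is the Zariski closure of the image of $\operatorname{Stab}_{\widehat G(k)}\Pi(x)$ in $GL(V)$, for any $x$. If $k$ is non-archimedean, it is $G$.*

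The invariance hypothesis can also be weakened. As far as I know, the next statement is new even for the Hodge bundle. It is in the spirit of Iozzi's nonlinear Borel density theorem for lattices [Io].

**Theorem 3.** *A subbundle invariant under a single $g_\tau$, $\tau\ne0$, is invariant under all $g_t$.*

*Suppose moreover that $SL(2,\mathbb R)$ itself, and not only its universal cover, acts on the flat bundle, as it does when $\rho$ comes from the mapping class group. Then a subbundle invariant under a Zariski dense subgroup of $SL(2,\mathbb R)$ is invariant under $SL(2,\mathbb R)$.*

Parts (a)–(c) of the following corollary extend the flatness, orthogonality and semisimplicity statements of [AEM] to general local systems.

**Corollary 4.** *Let $k=\mathbb R$ or $\mathbb C$.*

*(a) Either every invariant subbundle and section of every tensor construction on $V$ is flat, or there is an algebraic homomorphism $G\to PSp(p(T))$ taking each $\rho(\gamma)$ to the class of $h(\gamma)$. The first alternative holds if $\rho$ is unitary, if $G$ is solvable, or if $\dim V<\dim p(T)$.*

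*(b) Let $k=\mathbb R$, and let $F\subset V$ be an invariant subbundle with an invariant measurable inner product. Then every flat pairing $V\times p(T)\to\mathbb R$ vanishes on $F\times p(T)$.*

*(c) If $\rho$ is semisimple, every invariant subbundle has an invariant complement.*

*(d) Two local systems related by an invariant measurable isomorphism have the same character. If they are semisimple, they are isomorphic.*

The second alternative in (a) is needed. If $\dim p(T)\ge4$, then $p(a)\wedge p(b)$ spans an invariant isometric line in $\Lambda^2p(T)$ that is not flat.

The theorems apply to all linear representations of mapping class groups. Over hyperelliptic strata they also apply to braid group representations, such as the Burau and Lawrence–Krammer representations at arbitrary complex parameters. The earlier methods are unavailable in this generality. Already over a curve, the cocycle is not log-integrable if a cusp monodromy has an eigenvalue off the unit circle [EKMZ].

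### Method

In §3 we show that a line subbundle invariant under the geodesic flow is locally an intersection $W^s(a)\cap W^u(b)$. For integrable cocycles, a statement of this kind follows from Oseledets' theorem and Ledrappier's invariance principle [Le]. We give a direct proof, using Hopf's argument and Furstenberg's device of minimal subspaces [Fu].

Invariance under one shear then expresses $W^u(y+z)$ rationally in terms of finitely many functions of $y$ and finitely many functions of $z$. This is an addition theorem in the sense of Weierstrass (see [Ab]). In §4 we show that measurable functions with an addition theorem are meromorphic on some open set, and continue meromorphically to the whole space. Since $W^u$ is homogeneous, it is rational.

## 2. Facts about the base

The measure $\nu$ is in the Lebesgue class, and every $g_\tau$ with $\tau\neq0$ is ergodic by Moore's theorem [Zi, §2.2]. The group $\Gamma$ acts properly discontinuously, and a subgroup of finite index acts freely. We use two further known facts. Neither involves $V$.

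**(H) Hyperbolicity** ([Fo, §2]; see also [AEM, §§5–6]). At almost every point, tangent vectors $(v,0)$ with $\langle v,b\rangle=0$ are exponentially contracted by $g_t$ as $t\to-\infty$, along returns to any compact set. The same holds for $(0,v)$ with $\langle a,v\rangle=0$ as $t\to+\infty$.

**(M) Monodromy of $T$** ([AEM, Theorem 1.4], [EFW, §4]). The radical of $\langle\,,\rangle$ is $T_0=T\cap\ker p$, and $\Gamma$ acts on it through a finite group. The identity component of the Zariski closure of $h(\Gamma)$ is
$$G_T=Sp(p(T))\ltimes U,\qquad U=\operatorname{Hom}(p(T),T_0).$$

For $k=\mathbb R$ or $\mathbb C$, the Lie group $G_T(k)$ is connected and transitive on $X(k)$. Hence $\widehat G(k)$ is transitive on $X(k)$.

A *box* is a relatively compact open subset of $\widetilde{\mathcal N}$ that period coordinates identify with a product $A\times B$ of bounded convex open sets. For $(a,b)$ in a box put $c=\langle a,b\rangle$. The positive diagonal group moves this point to two points of $\widetilde{\mathcal N}_1$, with periods
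$$x^u(a,b)=(a/c,\ b),\qquad x^s(a,b)=(a,\ b/c).$$
They satisfy $x^s=g_{\log c}x^u$, and $(a,b)\mapsto(x^u,\log c)$ is a local diffeomorphism.

Extend functions from $\widetilde{\mathcal N}_1$ to $\widetilde{\mathcal N}$ by scale invariance. By Fubini, a function $\psi$ invariant under all $g_t$ satisfies
$$\psi(x^u(a,b))=\psi(a,b)=\psi(x^s(a,b))\quad\text{a.e.}\tag{2.1}$$

We use the continuous $\Gamma$-invariant Finsler metric of [AGY, §2.2]:
$$\|(v,w)\|_x=\sup_\alpha\frac{|v(\alpha)+iw(\alpha)|}{|a(\alpha)+ib(\alpha)|},$$
where $\alpha$ runs over the saddle connections of $x$.

Each of the next two lemmas has a mirror image, obtained by exchanging $a$ with $b$, $x^u$ with $x^s$, and $t$ with $-t$.

**Lemma 2.1.** *In a box, choose $a,a'\in A$ and $b\in B$ independently and uniformly. Put $x=x^u(a,b)$ and $x'=x^u(a',b)$.*

*(a) Almost surely $\operatorname{dist}(g_tx,g_tx')\to0$ as $t\to-\infty$.*

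*(b) For every $\epsilon>0$ there is $\delta>0$ such that, if $K\subset\widetilde{\mathcal N}_1$ is $\Gamma$-invariant and $\nu(K/\Gamma)>1-\delta$, then $\Pr(g_tx\notin K)<\epsilon$ for all $t$.*

*Proof.* The path $s\mapsto x^u((1-s)a+sa',b)$ has tangent vectors $(v,0)$ with $\langle v,b\rangle=0$. The image of such a vector under $g_t$ has norm
$$\sup_\alpha\frac{|v(\alpha)|}{|a(\alpha)+ie^{-2t}b(\alpha)|},$$
where $(a,b)$ now denotes the periods of its base point. This is nonincreasing as $t$ decreases. By (H), recurrence and Fubini, it tends to zero at almost every point of almost every such path. Dominated convergence gives (a).

Part (b) holds because $\nu$ is invariant and the law of the projection of $x$ is absolutely continuous with respect to $\nu$. ∎

Call a map $\psi$ on $\widetilde{\mathcal N}_1$ a *piecewise function of $b$* if there are countably many Borel maps $Z_j$ on $T$ such that, for almost every $x$, we have $\psi(x)=Z_j(b(x))$ for some $j$.

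**Lemma 2.2.** *Let $\psi$ be measurable, $\Gamma$-equivariant and $g_\tau$-invariant, where $\tau\neq0$, with values in $\operatorname{Gr}(V)$ or in a countable $\Gamma$-set. If $\psi$ is a piecewise function of $b$, then in every box $\psi(x^u(a,b))$ is almost everywhere a function of $b$ alone.*

*Proof.* Passing to a finite cover, where Lemma 2.1 still holds, we may assume that $\Gamma$ acts freely. Fix $\epsilon$, and take $\delta$ as in Lemma 2.1. In a measurable fundamental domain choose finitely many disjoint compact sets $C_j$, of total measure greater than $1-\delta$, such that $\psi$ is a function of $b$ on each translate $\gamma C_j$.

These translates are disjoint and locally finite. Since $\Gamma$ acts isometrically, their mutual distances are bounded below. For very negative $t\in\tau\mathbb Z$, the points $g_tx$ and $g_tx'$ therefore lie in the same translate with probability at least $1-3\epsilon$. They have the same $b$-coordinate, so on this event $\psi(x)=\psi(x')$. Now let $\epsilon\to0$. ∎

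## 3. Invariant lines are intersections

Using a partition of unity, choose a continuous $\Gamma$-equivariant family of norms $\|\cdot\|_x$ on $V$. We impose no growth condition on it.

Fix $\tau\ne0$ and a $g_\tau$-invariant line subbundle $E$. For a $g_\tau$-invariant subbundle $D\supset E$ and $t\in\tau\mathbb Z$, let $\kappa^D_t(x)$ be the operator norm of parallel transport from $x$ to $g_tx$ on $\operatorname{Hom}(E,D/E)$. In terms of quotient norms,
$$\kappa_t^D(x)=\frac{\|e\|_x}{\|e\|_{g_tx}}\ \sup_{w\in D(x)\setminus E(x)}\frac{\|w+E(x)\|_{g_tx}}{\|w+E(x)\|_x},\qquad 0\ne e\in E(x).$$
This is a function on $\mathcal N_1$. We take it to be zero if $D=E$.

**Proposition 3.1.** *There are subbundles $W^u,W^s\supset E$, invariant under every $g_t$ that preserves $E$, with the following properties.*

*(a) In every box, $W^u(x^u(a,b))$ is almost everywhere a function $W^u(b)$. If $d$ is its rank, then*
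$$W^u(b)=\sum_{i=1}^dE(x^u(a_i,b))\quad\text{for a.e. }(a_1,\dots,a_d,b).$$
*The mirror statement holds for $W^s(x^s(a,b))=W^s(a)$.*

*(b) In $\nu$-measure, $\kappa_t^{W^u}\to0$ as $t\to-\infty$ and $\kappa_t^{W^s}\to0$ as $t\to+\infty$, with $t\in\tau\mathbb Z$.*

*(c) $W^u\cap W^s=E$.*

*Proof.* We construct $W^u$ and prove (a) and (b) for it. The case of $W^s$ is symmetric.

**Construction.** For a Borel map $Z:T\to\operatorname{Gr}(V)$, of possibly varying dimension, put $d_Z(x)=\dim Z(b(x))$ if $E(x)\subset Z(b(x))$, and $d_Z(x)=\infty$ otherwise. The essential infimum of these functions is the infimum over a countable subfamily $Z_1,Z_2,\dots$. It is finite, since $Z\equiv V$ is allowed. Set $W^u(x)=Z_j(b(x))$ for the first $j$ attaining the infimum.

For every Borel $Z$ and almost every $x$,
$$E(x)\subset Z(b(x))\ \Longrightarrow\ W^u(x)\subset Z(b(x)).\tag{3.1}$$
Otherwise some $Z\cap Z_j$ would lower the essential infimum.

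Two piecewise functions of $b$ that contain $E$ and satisfy (3.1) contain each other, so they coincide. We have $b\circ\gamma=h(\gamma)b$ and $b\circ g_t=e^{-t}b$. Uniqueness therefore shows that $W^u$ is $\Gamma$-equivariant and invariant under every $g_t$ that preserves $E$. Its rank $d$ is constant by ergodicity.

**Proof of (a).** The first assertion is Lemma 2.2. Fix $a_1,\dots,a_j$ with $j<d$, and apply (3.1) to $Z(b)=\sum_{i\le j}E(x^u(a_i,b))$, extended by zero outside $B$. Since $\dim Z(b)<d$, we get $E(x^u(a,b))\not\subset Z(b)$ for almost every $(a,b)$. Induction and Fubini give the second assertion.

**Proof of (b).** It suffices to prove convergence in probability for $x=x^u(a,b)$ in each box. Let $|\cdot|$ be the maximum norm in a fixed basis of $V$, and choose $e(x)\in E(x)$ with $|e(x)|=1$. With maxima taken over $w\in W^u(x)$ satisfying $|w|\le1$, define
$$M_t(x)=\max\|w\|_{g_tx},\qquad M'_t(x)=\max\|w+E(x)\|_{g_tx},\qquad \beta_t(x)=\frac{\|e(x)\|_{g_tx}}{M_t(x)}.$$
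The norms $\|\cdot\|_x$ and $|\cdot|$ are uniformly comparable on the box, so
$$\kappa_t^{W^u}\le C\,\beta_t^{-1}M'_t/M_t.\tag{3.2}$$

Fix $n\ge d$. Choose $a_0,\dots,a_n,b$ independently and uniformly, and put $x_i=x^u(a_i,b)$. By Lusin's theorem, $E$ is continuous over compact subsets of $\mathcal N_1$ of measure arbitrarily close to one. Also $E(g_tx_i)=E(x_i)$. Lemma 2.1 therefore gives the following as $t\to-\infty$ in $\tau\mathbb Z$.

(i) With probability tending to one, the norms $\|\cdot\|_{g_tx_i}$ agree up to a factor 2.

(ii) The ratios $\|e(x_i)+E(x_0)\|_{g_tx_0}/\|e(x_i)\|_{g_tx_0}$ tend to zero in probability.

By (a), almost surely any $d$ of the vectors $e(x_i)$ form a basis of $W^u(b)$. So there is a random $c_n>0$, independent of $t$, such that for every seminorm $q$ on $W^u(b)$ and every set $I$ of $d$ indices,
$$\max_{i\in I}q(e(x_i))\ge c_n\max_{|w|\le1}q(w).\tag{3.3}$$

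Apply (3.3) to $q(w)=\|w+E(x_0)\|_{g_tx_0}$ and use (ii). This shows that $M'_t/M_t\to0$ in probability.

Next apply (3.3) to $q=\|\cdot\|_{g_tx_0}$. On the event (i), at most $d-1$ of the indices $1,\dots,n$ satisfy $\beta_t(x_i)<c_n/4$. The $x_i$ are identically distributed, so taking expectations gives, for every $\epsilon>0$,
$$\limsup_{t\to-\infty}\Pr(\beta_t<\epsilon)\le\frac{d-1}{n}+\Pr(c_n<4\epsilon).$$
The right side is arbitrarily small if we take first $n$ large and then $\epsilon$ small. Now (3.2) proves (b).

**Proof of (c).** Suppose $D=W^u\cap W^s$ is larger than $E$. By ergodicity it is larger almost everywhere, and so
$$\kappa^D_t(x)\,\kappa^D_{-t}(g_tx)\ge1.$$
By (b) and invariance of $\nu$, both factors tend to zero in measure as $t\to+\infty$. This is a contradiction. ∎

If $E$ is invariant under all $g_t$, then (2.1) gives, in every box,
$$E(a,b)=W^s(a)\cap W^u(b)\quad\text{a.e.}\tag{3.4}$$

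## 4. Measurable addition theorems

Let $Y,Z$ be nonempty open subsets of real vector spaces. A *kernel* is a finite sum $\sum u_i(y)v_i(z)$ with $u_i,v_i$ measurable and $k$-valued. Kernels form a $k$-algebra.

A function on $Y\times Z$ is *split* if it equals $P/Q$ almost everywhere, where $P,Q$ are kernels and $Q\ne0$ almost everywhere. A map $Y\times Z\to\operatorname{Gr}(V)$ is *split* if, almost everywhere, it has constant dimension and is spanned by a fixed finite family of vectors whose coordinates are kernels. A measurable subspace of constant dimension that depends on only one of the two variables is split.

**Lemma 4.1.** *Sums and intersections of split maps are split, provided their dimension is almost everywhere constant. In a suitable basis of $V$, a split map is almost everywhere the graph of a matrix with split entries.*

*Proof.* The zero set of a nonzero polynomial over $k$ has Haar measure zero. By Fubini, if $F$ is split of dimension $d$, almost any $d$ constant linear combinations of its spanning vectors give a basis $f_1,\dots,f_d$ almost everywhere.

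The annihilator of $F$ is spanned by the functionals $\det(f_1,\dots,f_d,\,\cdot\,,v_1,v_2,\dots)$, where the $v_j$ range over a fixed basis of $V$. So the annihilator is split. The assertion about sums is immediate, and taking annihilators gives the one about intersections.

By Fubini again, in almost every basis of $V$ the first maximal minor of $(f_1,\dots,f_d)$ is nonzero almost everywhere. Cramer's rule gives the last assertion. ∎

**Proposition 4.2.** *Let $Y,Z\subset\mathbb R^m$, and let $\varphi:Y+Z\to k$ be measurable, with $\varphi(y+z)$ split. Then on some nonempty open subset of $Y+Z$, the function $\varphi$ agrees almost everywhere with*

- *a constant, if $k$ is non-archimedean;*
- *the restriction of a function meromorphic on all of $\mathbb C^m$, if $k=\mathbb C$.*

*Proof.* By shrinking $Y$ and $Z$, we may at any stage arrange that $Y+Z$ lies in a prescribed nonempty open subset of the original sum.

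**Step 1: continuity.** This is a Steinhaus-type argument, familiar in the theory of functional equations [Já]. Write $\varphi(y+z)=P/Q$. By Lusin's theorem there are compact sets $Y_0\subset Y$ and $Z_0\subset Z$ of positive measure such that $f=P/Q$ is defined and continuous on $Y_0\times Z_0$.

The measure of $Y_0\cap(w-Z_0)\cap(w'-Z_0)$ is continuous in $(w,w')$ and positive somewhere on the diagonal. It is therefore positive for all $w,w'$ in some ball $\Omega$. By Fubini, for $w,w'$ in a conull subset of $\Omega$ there is $y$ in this intersection with
$$\varphi(w)=f(y,w-y),\qquad \varphi(w')=f(y,w'-y).$$
Since $f$ is uniformly continuous, $\varphi$ agrees almost everywhere on $\Omega$ with a continuous function.

If $k$ is non-archimedean, it is totally disconnected, so this function is constant. From now on $k=\mathbb C$ and $\varphi$ is continuous on $Y+Z$.

**Step 2: interpolation.** Write the splitting as
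$$\varphi(y+z)=\frac{f(y)\cdot u(z)}{q(y)\cdot u(z)},\tag{4.1}$$
where $f,q,u$ are measurable with values in $\mathbb C^\ell$ and the dot product is bilinear. Let $\mathcal U$ be the smallest subspace containing $u(z)\otimes u(z)$ for almost every $z$. Let $Z^*$ be the conull set of $z$ such that $u(z)\otimes u(z)\in\mathcal U$ and (4.1) holds, with nonzero denominator, for almost every $y$.

In any prescribed conull subset of $Z^*$ we can choose $z_1,\dots,z_n$ so that the tensors $u(z_i)\otimes u(z_i)$ span $\mathcal U$. Put
$$\eta(y)=(\varphi(y+z_1),\dots,\varphi(y+z_n)).$$

*Claim.* There are a nonempty open set $Y'\subset Y$ and polynomial maps $\tilde f,\tilde q:\mathbb C^n\to\mathbb C^\ell$ such that
$$\varphi(y+z)\ \tilde q(\eta(y))\cdot u(z)=\tilde f(\eta(y))\cdot u(z)\qquad(y\in Y',\ z\in Z^*).\tag{4.2}$$
Moreover, $\tilde q(\eta(y))\cdot u(z)$ is nonzero almost everywhere on $Y'\times Z$, and is nonzero for all $y\in Y'$ when $z$ is one of the $z_i$.

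To prove the claim, put $s(y,z)=(-u(z),\varphi(y+z)u(z))\in\mathbb C^{2\ell}$. By (4.1), the vector $(q(y)\cdot u(z))\,s(y,z)$ is the image of $u(z)\otimes u(z)$ under a linear map depending only on $y$. So for each $z\in Z^*$ and almost every $y$,
$$s(y,z)\in\mathcal S(y):=\operatorname{span}_i s(y,z_i).$$

The vectors $s(y,z_i)$ are affine functions of the continuous map $\eta(y)$. Let $Y'$ be the open set where $\dim\mathcal S(y)$ is maximal. Cofactors give finitely many polynomial functions of $\eta(y)$ that span the annihilator of $\mathcal S(y)$ for all $y\in Y'$. Any constant linear combination $(\tilde f,\tilde q)$ of them satisfies (4.2), first for almost every $y$ and then for every $y$ by continuity.

For almost every $y$, this annihilator contains $(f(y),q(y))$. For each $z\in Z^*$ we have $q(y)\cdot u(z)\ne0$ for almost every $y$. By Fubini, almost every linear combination therefore makes $\tilde q(\eta(y))\cdot u(z)$ nonzero almost everywhere on $Y'\times Z$ and on each $Y'\times\{z_i\}$. Shrinking $Y'$ proves the claim.

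**Step 3: analyticity.** Let $e_1,\dots,e_m$ be the standard basis of $\mathbb R^m$. Translation is continuous in measure, so there are $\delta_r\downarrow0$ such that $u(z+\delta_re_j)\to u(z)$ for every $j$ and almost every $z$. In Step 2, choose the $z_i$ to have this property, and also to satisfy $z_i+\delta_re_j\in Z^*$ for all large $r$.

Fix a closed cube $J\subset Y'$ and an index $j$. By (4.2),
$$\eta_i(y+\delta_re_j)-\eta_i(y)=\frac{\big(\tilde f(\eta(y))-\eta_i(y)\tilde q(\eta(y))\big)\cdot u(z_i+\delta_re_j)}{\tilde q(\eta(y))\cdot u(z_i+\delta_re_j)}.$$
The denominators converge uniformly on $J$ to nowhere vanishing polynomials in $\eta$. The vector $N_r$ of numerators lies in a fixed finite-dimensional space of maps $J\to\mathbb C^n$ that are polynomial in $\eta$.

If $N_r=0$ for infinitely many $r$, continuity gives $\partial_j\eta=0$ on $J$. Otherwise put $\epsilon_r=\sup_J|N_r|$. Along a subsequence, $N_r/\epsilon_r$ converges uniformly to a nonzero element of that space. Hence
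$$\eta(y+\delta_re_j)-\eta(y)=\epsilon_r\big(\xi(\eta(y))+o(1)\big)$$
uniformly on $J$. Here $\xi$ is a rational vector field, holomorphic near $\eta(J)$, and $\xi\circ\eta\not\equiv0$.

Summing along a segment $[y,y+se_j]\subset J$ gives
$$\eta(y+se_j)-\eta(y)+o(1)=\frac{\epsilon_r}{\delta_r}\left(\int_0^s\xi(\eta(y+te_j))\,dt+o(1)\right).$$
The integral is nonzero for some segment, so $\epsilon_r/\delta_r$ has a finite limit $\lambda$. Passing to the limit for every segment gives $\partial_j\eta=\lambda\,\xi(\eta)$.

Thus in each coordinate direction $\eta$ solves an autonomous differential equation with holomorphic right side. Near an interior point $y_0$ of $J$, it is obtained by applying the $m$ local flows successively to $\eta(y_0)$. So $\eta$ is real-analytic there, and $\varphi$ is real-analytic on a nonempty open set.

**Step 4: continuation.** Translate so that $0\in Y$, $0\in Z$, and $\varphi$ extends holomorphically to the ball $B_R\subset\mathbb C^m$. Shrink $Y$ and $Z$ into $B_{R/4}$.

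Step 2 replaces the functions of $y$ in the splitting by polynomials in the $\varphi(y+z_i)$, and leaves the functions of $z$ unchanged. Apply it a second time with the variables exchanged. On a nonempty real open set we obtain
$$\varphi(y+z)=\frac{P\big((\varphi(y+z_i))_i,(\varphi(y_j+z))_j\big)}{Q\big((\varphi(y+z_i))_i,(\varphi(y_j+z))_j\big)}.\tag{4.3}$$
Here $P,Q$ are polynomials, $y_j,z_i\in B_{R/4}$, and the denominator is not identically zero.

Suppose $\varphi$ extends meromorphically to $B_{R'}$ with $R'\ge R$. The right side of (4.3) is then a meromorphic function $F$ on $B_{3R'/4}\times B_{3R'/4}$. By the identity theorem, $F(y,z)=\varphi(y+z)$ near the origin, so $F$ is holomorphic there. Consequently $F(w/2,w/2)$ is a well-defined meromorphic function on $B_{3R'/2}$, and it extends $\varphi$. Iterating extends $\varphi$ to $\mathbb C^m$. ∎

## 5. Proof of Theorem 1

By the Plücker embedding we may assume that $E$ is a line subbundle. If $k=\mathbb R$, we complexify. The resulting map $\Phi$ will be real on an open set of real points, and hence defined over $\mathbb R$. When $k$ is non-archimedean, the word "rational" in this section means "constant".

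Let $W^u$ and $W^s$ be given by Proposition 3.1.

**Step 1: $W^u$ has an addition theorem.** Let $S$ be the lifted shear, acting on periods by $S(a,b)=(a,a+b)$. Choose a box $A\times B$ that $S$ maps into another box $A'\times B'$. Write $W'^s$ and $W'^u$ for the functions in (3.4) on the second box. Since $E$ is $S$-invariant,
$$E(a,b)=W'^s(a)\cap W'^u(a+b)\quad\text{for a.e. }(a,b)\in A\times B.\tag{5.1}$$

Choose nonempty open sets $A_0,Y,Z\subset T$ with $A_0-Z\subset A$ and $Y+Z\subset B$. In Proposition 3.1(a), substitute $a_i=\alpha_i-z$ and $b=y+z$. This substitution is a submersion, so it preserves almost-everywhere identities. By (5.1) and Fubini, we can fix $\alpha_1,\dots,\alpha_d\in A_0$ such that
$$W^u(y+z)=\sum_{i=1}^d\Big(W'^s(\alpha_i-z)\cap W'^u(\alpha_i+y)\Big)\quad\text{for a.e. }(y,z).\tag{5.2}$$

Each intersection has dimension one and the sum has dimension $d$. By Lemma 4.1, the map $(y,z)\mapsto W^u(y+z)$ is split. In a suitable basis, $W^u$ is therefore the graph of a matrix each of whose entries $\varphi$ satisfies the hypothesis of Proposition 4.2.

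**Step 2: $W^u$ is rational on an open set.** Apply Proposition 4.2 to the entries in turn, shrinking the open set each time. In the non-archimedean case this finishes the step. If $k=\mathbb C$, all entries agree on a common open set with meromorphic functions on $T\otimes\mathbb C$.

Invariance of $W^u$ under $g_t$ gives $\varphi(\lambda y)=\varphi(y)$ for real $\lambda$ near 1. By analytic continuation this holds for all $\lambda\in\mathbb C^*$.

Near the origin write $\varphi=f_1/f_0$ with $f_0,f_1$ holomorphic. For generic small $y$ we have $f_1(\lambda y)=\varphi(y)f_0(\lambda y)$. Comparing coefficients of powers of $\lambda$ shows that $\varphi$ is a quotient of homogeneous polynomials of equal degree.

**Step 3: $W^u$ is rational globally.** For a rational map $\Psi:T\dashrightarrow\operatorname{Gr}_d(V)$ that is homogeneous of degree zero, put
$$\Omega_\Psi=\{x\in\widetilde{\mathcal N}_1: W^u(x)=\Psi(b(x))\}.$$
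The map $b:\widetilde{\mathcal N}_1\to T$ is a submersion, so distinct maps $\Psi$ give sets that are disjoint modulo null sets. Hence only countably many $\Omega_\Psi$ have positive measure. By Step 2, at least one does.

These sets are $g_t$-invariant, and $\Gamma$ permutes them through $\Psi\mapsto\rho(\gamma)\Psi h(\gamma)^{-1}$. By ergodicity their union is conull. We obtain a $\Gamma$-equivariant, $g_t$-invariant map $x\mapsto\Psi_x$ with countably many values.

By Lemma 2.2, its mirror image and (2.1), this map is in every box both a function of $b$ alone and a function of $a$ alone. So it is almost everywhere constant on every box, and hence on the connected space $\widetilde{\mathcal N}$. Thus $W^u=\Psi^u\circ b$ for a single rational map $\Psi^u$.

**Step 4: conclusion.** The same argument with the shear $(a,b)\mapsto(a+b,b)$ gives $W^s=\Psi^s\circ a$. Therefore
$$E=\Psi^s(a)\cap\Psi^u(b)\quad\text{a.e. on }\widetilde{\mathcal N}.$$
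In the non-archimedean case $E$ is constant, which proves (2).

For $k=\mathbb C$, the right side defines a rational map on $T\times T$. It is invariant under $GL^+(2,\mathbb R)$, hence under $GL(2,\mathbb C)$. So it descends to a rational map $\Phi:X\dashrightarrow\mathbb P(V)$, which is $\Gamma$-equivariant.

The domain of definition of $\Phi$ is nonempty, Zariski open and $h(\Gamma)$-invariant. By (M) it is all of $X$. Equivariance is a Zariski closed condition on the group element, so $\Phi$ is $\widehat G$-equivariant.

Finally, let $\sigma$ be an invariant section. Apply the result to the line spanned by $(\sigma,1)$ in $V\oplus k$. By equivariance and transitivity, the last coordinate vanishes nowhere on $X(\mathbb C)$. So $\sigma$ is given by a morphism $X\to V$. The map $\operatorname{span}(a,b)\mapsto a\wedge b/\langle a,b\rangle$ embeds $X$ as a closed subvariety of $\Lambda^2T$, so this morphism is the restriction of a polynomial. ∎

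## 6. Consequences

**Proof of Theorem 2.** The deduction of the hull from algebraicity follows [EFW, §3].

Let $k=\mathbb R$ or $\mathbb C$, and let $H_x$ be the group in the statement. Since $\widehat G(k)$ is transitive on $X(k)$, the groups $H_x$ are all conjugate. Moreover, $\Pi$ gives an invariant equivariant map
$$\widetilde{\mathcal N}_1\to X(k)=\widehat G(k)/\operatorname{Stab}\Pi(x)\to GL(V)/H_x.$$

Conversely, suppose there is such a map to $GL(V)/H$. By Chevalley's theorem, $H$ is the stabilizer of a line in an algebraic representation $V'$ of $GL(V)$. We get an invariant line subbundle $E\subset V'$ whose fibres have stabilizers conjugate to $H$. By Theorem 1, $E=\Phi\circ\Pi$ for a morphism $\Phi$ that is equivariant under $\Gamma$, and hence under $\widehat G$. So $H_x$ stabilizes $E(x)$ for almost every $x$, and lies in a conjugate of $H$.

For non-archimedean $k$, the constant map gives a reduction to $G$. Any line $E$ as above is flat, so it is fixed by $\rho(\Gamma)$ and hence by $G$. ∎

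**Proof of Corollary 4.**

(a) Work with complex points. The group $K=\{g:(1,g)\in\widehat G\}$ is normal in the Zariski closure of $h(\Gamma)$. Its image in the simple group $PSp(p(T))$ is therefore trivial or everything.

If the image is trivial, the map $\widehat G\to PSp(p(T))$ factors through $G$. This is the second alternative.

Otherwise $K^\circ\subset G_T$ surjects onto $Sp(p(T))$. The commutators of $U$ with an element of $K^\circ$ lying over $-1$ fill out $U$, so $K\supset G_T$. Every $\widehat G$-equivariant map from $X$ to a $G$-variety is then constant. Theorem 1 gives the first alternative.

The second alternative is impossible if $G$ is solvable. It is impossible if $\rho(\Gamma)$ is bounded, because a Zariski dense subgroup of the real symplectic group is unbounded. By Levi's theorem it also forces an embedding $\mathfrak{sp}(p(T))\subset\mathfrak{gl}(V)$ after complexification, and hence $\dim V\ge\dim p(T)$.

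(b) Let $\beta$ be the pairing. Define $q_x(w)=\|\beta(\cdot,w)|_{F(x)}\|^2$, using the invariant inner product. This is an invariant family of positive semidefinite quadratic forms on $p(T)$.

By Theorem 1 and (M), $q_x$ is invariant under $Sp(p\Pi(x))\times Sp(p\Pi(x)^\perp)$. A symplectic group is transitive on nonzero vectors, so $q_x$ vanishes on both summands. Being semidefinite, it is zero.

(c) The unipotent radical $R$ of $\widehat G$ acts trivially on the semisimple module $V$. It projects onto the unipotent radical $U$ of $G_T$, so $R=1\times U$.

Fix $\pi\in X(k)$. The group $U$ is transitive on the planes lying over $p(\pi)$, so the stabilizers of $\pi$ and of $p(\pi)$ have the same image in $GL(V)$. The stabilizer of $p(\pi)$ in $\widehat G/R$ is an extension of $Sp(p\pi)\times Sp(p\pi^\perp)$ by a normal subgroup of the reductive group $\widehat G/R$. It is therefore reductive.

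Hence $\Phi(\pi)$ has a complement $C$ invariant under the stabilizer of $\pi$. The rule $g\pi\mapsto gC$, for $g\in\widehat G(k)$, defines an invariant complement to $\Phi\circ\Pi$.

(d) Form $\widehat G$ for $V_1\oplus V_2$. By Theorem 1, the isomorphism comes from a $\widehat G$-equivariant morphism $X\to\operatorname{Hom}(V_1,V_2)$. By transitivity, all its values are invertible. So an element of $\widehat G(\mathbb C)$ that fixes a point of $X(\mathbb C)$ has equal traces on $V_1$ and $V_2$.

Consider the elements whose eigenvalues on $p(T)$ are distinct and avoid the finite set of eigenvalues occurring on $T_0$. They are Zariski dense, since every component of $\widehat G$ surjects onto $Sp(p(T))$. For such an element, eigenvectors in $p(T)\otimes\mathbb C$ for a pair $\mu,\mu^{-1}$ lift to eigenvectors in $T\otimes\mathbb C$. These lifts span a fixed point of $X(\mathbb C)$. Thus the two traces agree on all of $\widehat G$. ∎

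## 7. Proof of Theorem 3

We may again assume that $E$ is a line subbundle, and that $k$ is $\mathbb C$ or non-archimedean. Suppose that $E$ is $g_\tau$-invariant.

**Step 1: the flow acts through a projective representation.** Call two $g_\tau$-invariant line subbundles of $V$ *isomorphic* if there is a measurable, $\Gamma$-equivariant, $g_\tau$-invariant isomorphism between them.

Pairwise non-isomorphic line subbundles are in direct sum. Indeed, ranks of sums are constant by ergodicity, and in a minimal dependent family one member projects isomorphically onto another. So there are at most $\dim V$ isomorphism classes. The group $\mathbb R$ permutes them by $E'\mapsto E'\circ g_t$. Being divisible, it fixes each class.

Let $\mathcal H$ be the space of measurable, $\Gamma$-equivariant, $g_\tau$-invariant bundle maps $E\to V$. The coefficients of a minimal pointwise linear relation among elements of $\mathcal H$, normalized so that one of them is 1, are invariant functions. They are constant by ergodicity. Hence $\dim\mathcal H\le\dim V$, and $\sigma\mapsto\sigma(E)$ identifies $\mathbb P(\mathcal H)$ with the class of $E$.

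The flow acts on $\mathbb P(\mathcal H)$ by the projective maps
$$\sigma\mapsto(\sigma\circ g_t)\,\iota_t,$$
where $\iota_t:E\to E\circ g_t$ is any isomorphism.

Give line subbundles the topology of local convergence in measure. The compact space $\mathbb P(\mathcal H)$ embeds continuously, and every orbit $t\mapsto E'\circ g_t$ is continuous. A projective map depends continuously on the image of a projective frame. We therefore obtain a continuous homomorphism
$$\mathbb R/\tau\mathbb Z\to PGL(\mathcal H).$$
We must show that it is trivial. For non-archimedean $k$ this is automatic, since the target is totally disconnected.

**Step 2: there is no rotation.** Suppose $k=\mathbb C$ and the homomorphism is nontrivial. It has the form $\exp(tD)$ with $\exp(\tau D)$ scalar. So $D$ is diagonalizable and has eigenvectors $\sigma_1,\sigma_2$ whose eigenvalues differ by $i\theta$, with $\theta$ real and nonzero.

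The lines $L_j=\sigma_j(E)$ are invariant under all $g_t$. Inside $V\oplus V$, put $L=L_1\oplus L_2$ and $E'=(\sigma_1,\sigma_2)(E)$. Then $E'$ is $g_\tau$-invariant, and
$$E'\circ g_t=\operatorname{diag}(1,e^{i\theta t})E'.\tag{7.1}$$

Apply Proposition 3.1 to $E'$, obtaining $W^u$ and $W^s$. The line bundle $\operatorname{Hom}(E',L/E')$ has a nonzero $g_\tau$-invariant section, namely $(\sigma_1e,\sigma_2e)\mapsto(0,\sigma_2e)$. If $f$ denotes its norm, then $\kappa_t^L=(f\circ g_t)/f$ for $t\in\tau\mathbb Z$. Since $\nu$ is invariant, this does not tend to zero in measure in either time direction. By Proposition 3.1(b) and ergodicity,
$$W^u\cap L=E'=W^s\cap L.$$

Now work in a box. By (3.4) applied to each $L_j$, and by Lemma 4.1, the map $L(a,b)$ is split. Hence so are
$$E'(x^u(a,b))=W^u(b)\cap L(a,b),\qquad E'(x^s(a,b))=W^s(a)\cap L(a,b).$$
Choose spanning vectors $(e_1,e_2)$ and $(e_1',e_2')$ for these two lines whose coordinates are kernels. Recall that $x^s=g_{\log\langle a,b\rangle}x^u$. By (7.1) and Fubini, for a generic linear form $\lambda$ on $V$,
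$$\langle a,b\rangle^{i\theta}=\frac{\lambda(e_2')\lambda(e_1)}{\lambda(e_1')\lambda(e_2)}\quad\text{a.e.}$$
Thus $\langle a,b\rangle^{i\theta}$ is split.

Shrink the box and choose $v\in T$ such that $\langle v,b\rangle$ and $\langle a,v\rangle$ do not vanish on it. We have
$$\langle a+sv,\ b+tv\rangle=\langle a,b\rangle+s\langle v,b\rangle+t\langle a,v\rangle.$$
For almost every $(a,b)$, the splitting restricts to a splitting in $(s,t)$. After an affine change of each variable, $(y+z)^{i\theta}$ is split on a product of intervals on which $y+z>0$.

By Proposition 4.2, a branch of $w^{i\theta}$ then extends to a single-valued meromorphic function on $\mathbb C$. This is impossible, because its monodromy around zero is $e^{-2\pi\theta}\ne1$. The first assertion of the theorem follows.

**Step 3: Zariski dense subgroups.** Suppose $E$ is invariant under a Zariski dense subgroup $\Lambda\subset SL(2,\mathbb R)$. Such a subgroup contains a hyperbolic element, and the square of that element is conjugate to some $g_\tau$. By the first assertion, applied to a translate of $E$, the stabilizer of $E$ contains a one-parameter subgroup $\exp(\mathbb R\xi)$ with $\xi\ne0$.

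The stabilizer also contains all $\Lambda$-conjugates of this subgroup. By Zariski density, $\operatorname{Ad}(\Lambda)\xi$ spans $\mathfrak{sl}_2(\mathbb R)$. These conjugates therefore generate $SL(2,\mathbb R)$. ∎
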